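\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
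\newcommand{\cV}{\mathcal{V}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\title{Anderson Localization for the Reduced Hartree-Fock Equations with Coulomb Interaction at Every Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the self-consistent Hamiltonian of the reduced Hartree-Fock equation (REHF) on $\R^3$, with Coulomb interaction and an Anderson type background charge of cubic symmetry, exhibits exponential and dynamical localization at the bottom of its spectrum. The positive temperature, the mean density and the strength of the disorder are arbitrary.
\end{abstract}

\section{Introduction}

In density functional theory, the electrons of a solid move in an effective potential which they help to create. If the nuclei are random, so is this potential, and one would like to know whether it produces Anderson localization. The theory of linear random operators does not answer this question. The Coulomb potential of the bare random charges diverges, and a finite potential remains only because the electrons screen the disorder. What remains is a nonlinear function of all the nuclear charges.

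We study this question for the reduced Hartree-Fock (REHF) model, that is, Kohn-Sham theory without exchange and correlation. Let $\kappa\geq0$ be the nuclear charge density on $\R^3$ and let $0<\beta<\infty$ be the inverse temperature. The electric potential $\varphi$ and the chemical potential $\mu$ enter the model only through $V=-\varphi-\mu$, and the REHF equation reads
\begin{equation}\label{eq:REHF}
\frac1{4\pi}\Delta V=\kappa-\rho[V],\qquad \rho[V]=\den f_{\rm FD}\big(\beta(-\Delta+V)\big).
\end{equation}
Here $f_{\rm FD}(t)=(1+e^t)^{-1}$, and $\den$ takes the diagonal of an integral kernel.

The REHF theory of disordered crystals was set up by Canc\`es, Lahbabi and Lewin \cite{CLL}. They derived the self-consistent equation for the Yukawa interaction, and proposed the spectral analysis of $-\Delta+V$ as a way to understand localization in an interacting crystal. For the Coulomb interaction at positive temperature, Chenn and Zhang \cite{CZ} solved \eqref{eq:REHF} when $\kappa$ is a small random perturbation of a constant. Screening of small defects in periodic crystals is proved in \cite{Lev,CLT}. None of these works determines the spectral type of a disordered Hamiltonian. Localization in Hartree-Fock theory was proved by Ducatez \cite{Duc} in the presence of a spectral gap, and by Matos and Schenker \cite{MS} and Matos \cite{Mat} at positive temperature. These results concern lattice models in which a weak, summable interaction perturbs a given Anderson Hamiltonian.

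Equation \eqref{eq:REHF} has no such reference Hamiltonian. Moreover, $V$ is not known to be monotone in the nuclear charges, so the usual proofs of the Wegner estimate and of Lifshitz tails both fail. Bourgain \cite{Bou} showed that analyticity can replace the Wegner estimate. Kr\"uger \cite{Kru} extended his method to correlated lattice potentials at large disorder, and pointed out that an initial scale estimate is what is missing at a band edge. For some non-monotone linear models, this estimate was obtained by finding the configurations of lowest energy \cite{KN,KLNS}. That is out of reach for \eqref{eq:REHF}. In this work we prove localization without knowing these configurations, and without a small or large parameter.

\begin{definition}\label{def:background}
An \emph{Anderson type background} is a random function
\[
\kappa_\om(x)=\kappa_{\rm per}(x)+\sum_{k\in\Z^3}\om_k\,\chi(x-k)
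\]
with the following properties. The functions $\kappa_{\rm per},\chi\geq0$ are bounded, $\kappa_{\rm per}$ is $\Z^3$-periodic, and $\chi\neq0$ has compact support. The $\om_k$ are i.i.d., and their law $\nu$ has a bounded density and a compact support $S\subset[0,\infty)$. Either $\min S>0$ or $\kappa_{\rm per}\ne0$. The background is \emph{cubic} if $\chi$ and $\kappa_{\rm per}$ are invariant under permutations and sign changes of the coordinates.
\end{definition}

The basic cubic example has $\kappa_{\rm per}=0$ and $\chi$ radial. It describes smeared nuclei with random charges.

We use the following conventions. We put $a=\min S$, $b=\max S$, $\Om=S^{\Z^3}$ and $(\tau_k\om)_j=\om_{j+k}$. Points of $\Z^3$ are called sites, and $|x|$ is the maximum norm. For a site $z$ and an integer $r\geq0$, let
\[
\La_r(z)=\{x:|x-z|<r+\tfrac12\},\qquad \La_r=\La_r(0),\qquad Q_z=\La_0(z).
\]
We call $r$ the radius of $\La_r(z)$, and write $\one_z$ for the indicator function of $Q_z$. The norm of $L^2(X)$ is $\|\cdot\|_X$. For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert-Schmidt norms. The positive constants $c,C$ may change from line to line, and $A\asymp B$ means $cB\le A\le CB$.

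\subsection{Main results}

We first need the self-consistent potential for backgrounds of any size. Given $0<\kappa_-\le\kappa_+$, let $\cK$ be the set of functions $\kappa$ with $0\le\kappa\le\kappa_+$ and $\int_{Q_z}\kappa\geq\kappa_-$ for all sites $z$.

\begin{theorem}\label{thm:screen}
Let $0<\beta<\infty$. For every $\kappa\in\cK$, equation \eqref{eq:REHF} has exactly one real bounded solution $V[\kappa]$. There are $r,\gamma,C>0$ such that $\kappa\mapsto V[\kappa]\in L^\infty$ extends to a bounded holomorphic map on the $r$-neighborhood of $\cK$ in $L^\infty(\R^3;\C)$. On this neighborhood,
\begin{equation}\label{eq:screen}
|V[\kappa](x)-V[\kappa'](x)|\le C\,\big\|e^{-\gamma|\cdot-x|}(\kappa-\kappa')\big\|_\infty .
\end{equation}
\end{theorem}

For an Anderson type background, let $V_\om=V[\kappa_\om]$ and $H_\om=-\Delta+V_\om$. By uniqueness, $V_{\tau_k\om}=V_\om(\cdot+k)$. Hence $E_0=\inf\spec H_\om$ is almost surely constant. Our main result is the following.

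\begin{theorem}\label{thm:main}
Let $0<\beta<\infty$ and let $\kappa_\om$ be a cubic Anderson type background. There are $\delta,m,C>0$ such that the following hold with $I=[E_0,E_0+\delta]$.
\begin{enumerate}
\item[(i)] Almost surely, $H_\om$ has pure point spectrum in $I$, and each eigenfunction $\psi$ with eigenvalue in $I$ satisfies $|\psi(x)|\le C_\psi e^{-m|x|}$.
\item[(ii)] For all sites $x,y$, with the supremum taken over Borel functions,
\[
\E\sup_{|F|\le1}\big\|\one_xF(H_\om)\one_I(H_\om)\one_y\big\|_1\le C\exp\big(-|x-y|^{1/300}\big).
\]
\item[(iii)] Each fixed $E\in I$ is almost surely not an eigenvalue. In particular, the eigenvalues almost surely accumulate at $E_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The choice $F(E)=e^{-itE}$ in (ii) gives strong dynamical localization with moments of all orders. The support $S$ may be arbitrarily short, as in \cite{CZ}, or arbitrarily long.
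\end{remark}

\begin{remark}
Cubic symmetry is used only in \eqref{eq:alpha}, to compare decay rates in different directions. The proof uses compactness and gives no value for $\delta$. It does not cover discrete laws $\nu$, zero temperature, or the edges of internal spectral gaps.
\end{remark}

\begin{remark}
Theorem \ref{thm:screen} is the REHF counterpart of the uniqueness and locality theorems of \cite{CLBL,NO} for the Thomas-Fermi-von Weizs\"acker model. Here it serves as a tool for Theorem \ref{thm:main}.
\end{remark}

Our substitute for monotonicity comes from charges far outside $S$. We show that a sufficiently heavy nucleus binds a state below $E_0$ in spite of screening. Hence the Green function at $E_0$, continued analytically in one nuclear charge, has a pole. It therefore cannot be constant in that charge, even on $S$. This is why we need Theorem \ref{thm:screen} for large data, however weak the disorder is.

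Section \ref{sec:potential} contains the proof of Theorem \ref{thm:screen} and the statement about heavy nuclei. In Section \ref{sec:msa} we deduce Theorem \ref{thm:main} from two estimates. The first, exponential decay at the energy $E_0$, is the heart of the paper and is proved in Section \ref{sec:edge}. The second controls resonances and is proved in Section \ref{sec:res}. Appendix \ref{app} collects the standard tools.

\section{The self-consistent potential: proof of Theorem \ref{thm:screen}}\label{sec:potential}

In this section $H=-\Delta+V$. We write $p_t$ and $Y$ for the convolution kernels of $e^{t\Delta}$ and $(1-\Delta)^{-1}$. The first lemma extends the screening mass of \cite{CZ,Lev} to all bounded potentials.

\begin{lemma}\label{lem:linear}
For every $N$ there is $\delta>0$ with the following property. The map $\rho$ extends holomorphically, with values in $L^\infty$ and with bounded derivatives up to order two, to
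\[
\cV=\{V\in L^\infty(\R^3;\C):\|V\|_\infty<N,\ \|\operatorname{Im}V\|_\infty<\delta\}.
\]
For $V\in\cV$, the operators $M_V=-d\rho[V]$ and $L_V=-\frac1{4\pi}\Delta+M_V$ satisfy
\begin{equation}\label{eq:coercive}
|M_V(x,y)|\le C(1+|x-y|^{-1})e^{-c|x-y|},\qquad \operatorname{Re}\lan W,L_VW\ran\geq c\|W\|_{H^1}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $P=e^{-\beta H}$, and let $P_0\geq0$ be the same operator for $\operatorname{Re}V$. By the Feynman-Kac formula, $|e^{-sH}(x,y)|\le Cp_s(x-y)$ for $s\le\beta$. Likewise, if $\theta$ is bounded with Lipschitz constant $c$, the kernel of $e^\theta Pe^{-\theta}-P_0$ is bounded by
\[
C(e^{c|x-y|}-1+\delta)\,p_\beta(x-y).
\]
For small $c$ and $\delta$, this operator has norm at most $1/2$, so $\|e^\theta(1+P)^{-1}e^{-\theta}\|\le2$. It follows that
\[
F:=f_{\rm FD}(\beta H)=P-P(1+P)^{-1}P
\]
has a continuous kernel, holomorphic in $V$ and bounded by $Ce^{-c|x-y|}$. The same holds with $2N,2\delta$ in place of $N,\delta$ if $\delta$ is small, so Cauchy's estimates bound the derivatives of $\rho$ on $\cV$.

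Duhamel's formula, applied to $F=1-(1+P)^{-1}$, gives
\[
M_V(x,y)=\int_0^\beta R_s(x,y)R_{\beta-s}(y,x)\,ds,\qquad R_s=e^{-sH}(1-F).
\]
The kernel of $R_s$ is symmetric and bounded by $Cp_s(x-y)+Ce^{-c|x-y|}$. This proves the first bound in \eqref{eq:coercive}.

Now let $V$ and $W\in C_c^\infty$ be real. Since $H\geq-N$, we have $R_s\geq cP$ as operators for $0\le s\le\beta$. Thus
\[
\lan W,M_VW\ran=\int_0^\beta\Tr(WR_sWR_{\beta-s})\,ds\geq c\Tr(WPWP)\geq0 .
\]
Since $P(x,y)\asymp p_\beta(x-y)$, we also have
\[
\Tr(WPWP)=\iint P(x,y)^2\Big(W(x)^2-\tfrac12(W(x)-W(y))^2\Big)\geq c\|W\|^2-C\|\nabla W\|^2 .
\]
A convex combination of the two lower bounds proves coercivity for real $V$. For a symmetric kernel, the operator norm on $L^2$ is at most the operator norm on $L^\infty$. Hence $\|M_V-M_{\operatorname{Re}V}\|\le C\delta$ on $L^2$, and coercivity persists on $\cV$ after decreasing $\delta$.
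\end{proof}

\begin{lemma}\label{lem:apriori}
Let $V$ be a real bounded solution of \eqref{eq:REHF} with $\kappa\in\cK$, and put $N=\max(1,\beta^{-1},-\inf V)$. Then
\begin{equation}\label{eq:apriori}
\rho[V]+|V|\le CN^{3/2},\qquad \inf\spec H\le\inf V+C\sqrt{\kappa_+},
\end{equation}
where $C$ depends only on $\kappa_-$. Moreover, $N$ is bounded in terms of $\kappa_+$ and $\beta$.
\end{lemma}

\begin{proof}
Write $\rho=\rho[V]$ and $t=1/N$. Since $f_{\rm FD}(\beta E)\le e^{-tE}$, the Feynman-Kac formula and Jensen's inequality give
\[
\rho\le(4\pi t)^{-3/2}\,\bar p*e^{-tV}\le CN^{3/2},\qquad \bar p=\frac1t\int_0^tp_{s(t-s)/t}\,ds .
\]
Suppose that $N':=\sup V\geq TN^{3/2}$, and let $U=N'-V\geq0$. Treating the cases $U\le N'/2$ and $U>N'/2$ separately, we find $e^{-tV}\le e^{-N'/2N}+2eU/N'$. Hence $\rho\le CT^{-1}(1+\bar p*U)$ for $T\geq1$. Since $Y*\bar p\le eY$,
\[
U=Y*(U+4\pi\kappa-4\pi\rho)\geq c\kappa_--CT^{-1}+(1-CT^{-1})\,Y*U .
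\]
For large $T$ this contradicts $\inf U=0$. This proves the first bound in \eqref{eq:apriori}.

Since $\Delta V\le4\pi\kappa_+$, we have $p_s*V\le V+4\pi\kappa_+s$. The trial functions $p_s(\cdot-x)^{1/2}$ with $s=\kappa_+^{-1/2}$ give the second bound.

Finally, suppose that $N=-\inf V$. Let $U=V+N\ge0$ and choose $x_0$ with $U(x_0)\le1$. The identity $U=Y*(U+4\pi\rho-4\pi\kappa)$ at $x_0$ gives
\[
\int_Q(U+\rho)\le C(1+\kappa_+),
\]
where $Q$ is the unit cube centered at $x_0$. Take translates $\psi_1,\dots,\psi_n\in C_c^\infty(Q)$ of fixed orthonormal functions. As $f_{\rm FD}(\beta E)\geq-E/2N$ for $E\geq-N$,
\[
\int_Q\rho\geq\frac1{2N}\sum_{i=1}^n\lan\psi_i,(N+\Delta-U)\psi_i\ran\geq\frac n2-\frac{C_n(1+\kappa_+)}N .
\]
Fixing $n$ large in terms of $\kappa_+$ bounds $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:screen}]
By Lemma \ref{lem:apriori}, we can choose $N$ so that all real bounded solutions with $\kappa\in\cK$ satisfy $\|V\|_\infty\le N-1$. Let $\cV$ be as in Lemma \ref{lem:linear}, and let $\mathcal X=\{W\in L^\infty:\Delta W\in L^\infty\}$ with the graph norm. On $\cV\cap\mathcal X$, define $\cF(V)=\frac1{4\pi}\Delta V+\rho[V]$. Then
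\begin{equation}\label{eq:secant}
\cF(V_1)-\cF(V_0)=-L(V_1-V_0),\qquad L=\int_0^1L_{tV_1+(1-t)V_0}\,dt .
\end{equation}
The operator $L$ inherits \eqref{eq:coercive}, so $\|W\|_{H^2}\le C\|LW\|$ on $H^2$.

Fix $x$, and let $\theta(y)=2\gamma(1+\sum_i(y_i-x_i)^2)^{1/2}$. By \eqref{eq:coercive}, $e^{-\theta}Le^\theta-L$ has norm $O(\gamma)$ from $H^1$ to $L^2$. If $W\in\mathcal X$, then $e^{-\theta}W\in H^2$. For small $\gamma$, Sobolev's inequality therefore gives
\begin{equation}\label{eq:weighted}
|W(x)|\le C\|e^{-\theta}W\|_{H^2}\le C\|e^{-\theta}LW\|\le C\|e^{-\gamma|\cdot-x|}LW\|_\infty .
\end{equation}
By \eqref{eq:secant} and \eqref{eq:weighted}, $\cF$ is injective and its inverse satisfies \eqref{eq:screen}.

The bound \eqref{eq:weighted} also holds along the segment from $L_V$ to $1-\frac1{4\pi}\Delta$. By the method of continuity, $L_V:\mathcal X\to L^\infty$ has a uniformly bounded inverse. The inverse function theorem now gives $r>0$ such that $\cF^{-1}$ is defined and holomorphic on the $r$-ball around $\cF(V)$, for every real $V\in\mathcal X$ with $\|V\|_\infty\le N-1$. By injectivity and complex conjugation, $\cF^{-1}$ maps real functions to real functions.

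The constant background $\kappa_+$ has a constant solution, because $\rho[V]$ takes every positive value on constants $V$. Since $\cK$ is convex and bounded, we reach any $\kappa\in\cK$ from $\kappa_+$ in finitely many steps of length less than $r$.
\end{proof}

The rest of the paper uses only the covariance and cubic symmetry of $V_\om$, and the next lemma. Let $\om^s$ denote the configuration $\om$ with $\om_0$ replaced by $s$.

\begin{lemma}\label{lem:family}
There are $b_*>b$, $0<\gamma\le1$ and $r>0$ such that the following hold with $\cU=\{s\in\C:\dist(s,[a,b_*])<r\}$. The map $\om\mapsto V_\om\in L^\infty$ extends to a bounded holomorphic map on $\cU^{\Z^3}$, real for real $\om$, and
\begin{equation}\label{eq:local}
|V_\om(x)-V_{\om'}(x)|\le C\sup_ke^{-\gamma|x-k|}|\om_k-\om_k'| .
\end{equation}
For every $\om\in\Om$,
\begin{equation}\label{eq:deep}
H_\om\geq E_0,\qquad \inf\spec H_{\om^{b_*}}\le E_0-3 .
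\end{equation}
\end{lemma}

\begin{proof}
For $\om\in\Om$ and large $s$, the background $\kappa_{\om^s}$ lies in a class $\cK$ with $\kappa_+\le Cs$ and with $\kappa_-$ independent of $s$. Test \eqref{eq:REHF} against a nonnegative function in $C_c^\infty$ which equals $1$ on the support of $\chi$. By \eqref{eq:apriori}, we get $s\int\chi\le CN^{3/2}$. Hence $\inf V_{\om^s}\le-cs^{2/3}$, and
\[
\inf\spec H_{\om^s}\le-cs^{2/3}+Cs^{1/2}.
\]
This determines $b_*$. Theorem \ref{thm:screen}, applied to a class containing all $\kappa_\om$ with $\om\in[a,b_*]^{\Z^3}$, gives the extension and \eqref{eq:local}. By \eqref{eq:local}, $\lan\psi,H_\om\psi\ran$ is continuous on $\Om$ in the product topology for $\psi\in C_c^\infty$. Sets of full measure are dense in $\Om$, so $H_\om\geq E_0$ for every $\om\in\Om$.
\end{proof}

From now on we subtract $E_0$ from $V_\om$, so that $E_0=0$.

\section{Multiscale argument: proof of Theorem \ref{thm:main}}\label{sec:msa}

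We use the multiscale scheme of \cite{FS,vDK}, in a form free of boundary conditions. Put
\[
[\psi]_{z,\ell}=\max_{z'\in\Z^3,\ |z'-z|\le\ell}\|\psi\|_{Q_{z'}} .
\]
Let $B\geq1$ be the constant of Theorem \ref{thm:edge} below. A site $z$ is \emph{$(\ell,m,E)$-regular} if
\begin{equation}\label{eq:regular}
\|\psi\|_{Q_z}\le e^{-m\ell}[\psi]_{z,\ell}+e^{B\ell}[(H_\om-E)\psi]_{z,\ell}\quad\text{for all }\psi\in H^2(\La_\ell(z)).
\end{equation}
A cube $\La_r(x)$ with $r\geq2$ is \emph{$(M,E)$-nonresonant}, where $M\ge1$, if for all $\psi\in H^2(\La_{r+2}(x))$,
\begin{equation}\label{eq:NR}
\|\psi\|_{\La_r(x)}\le M\big(\|\psi\|_{\La_{r+2}(x)\setminus\La_{r-2}(x)}+\|(H_\om-E)\psi\|_{\La_{r+2}(x)}\big).
\end{equation}
We record three elementary facts, for $m\le1$.

(F1) If $V_\om-E$ changes by at most $e^{-(B+1)\ell}$ on $\La_\ell(z)$, then \eqref{eq:regular} persists with $m-1/\ell$. By \eqref{eq:local}, there is an integer $D\geq1$ such that this applies to every change of $\om$ outside $\La_{D\ell}(z)$. Given $(\ell,m,E)$, call $z$ \emph{bad} if it is not $(\ell,m-1/\ell,E)$-regular for the configuration equal to $\om$ in $\La_{D\ell}(z)$ and to $a$ elsewhere. This event depends only on the charges in $\La_{D\ell}(z)$. A bad site is not $(\ell,m,E)$-regular, and every other site is $(\ell,m-2/\ell,E)$-regular.

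(F2) If $V_\om-E$ changes by at most $1/(2M)$ on $\La_{r+2}(x)$, then \eqref{eq:NR} persists with $3M$.

(F3) A cube $\La$ is $(CM,E)$-nonresonant if one of two operators has an inverse of norm at most $M$: the Dirichlet restriction of $H_\om-E$ to $\La$, or $H_\om-E-i\one_{\La^c}$ on $L^2(\R^3)$. To see this, apply the inverse bound to a smooth cutoff of $\psi$, and estimate the commutator by Caccioppoli's inequality.

The proof of Theorem \ref{thm:main} rests on the next two theorems, which we prove in Sections \ref{sec:edge} and \ref{sec:res}.

\begin{theorem}\label{thm:edge}
There are $B\geq1$ and $m_0\in(0,1]$ such that
\[
\lim_{\ell\to\infty}\PP\big(\text{all sites of $\La_\ell$ are $(\ell,m_0,0)$-regular}\big)=1 .
\]
\end{theorem}

\begin{theorem}\label{thm:res}
There are $c,C>0$ such that the following hold for all large $\ell$ and all $m\in[m_0/2,1]$.
\begin{enumerate}
\item[(a)] Let $C\ell\le r\le\ell^2$ and $t\geq1$. Consider the event that all sites of $\La_r\setminus\La_{5D\ell}$ are $(\ell,m,0)$-regular while $\La_r$ is not $(e^{t\ell},0)$-nonresonant. Its probability is at most $Ce^{-ct}$.
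\item[(b)] Let $|E|\le1$, and suppose that $0$ is $(\ell,m,E)$-regular with probability at least $1-\ell^{-100}$. Then each cube of radius at most $\ell^{14}$ is $(e^{\ell^{11}},E)$-nonresonant with probability at least $1-e^{-3\ell}$.
\end{enumerate}
\end{theorem}

The following deterministic lemma passes from one scale to the next.

\begin{lemma}\label{lem:descent}
Let $\ell$ be large, $m\in[m_0/2,1]$, $10\ell\le w\le R/4$, $4R\le L$ and $R^2M\le e^{mw/2}$. Suppose that the sites of $\La_L(x)$ which are not $(\ell,m,E)$-regular are covered by $J\geq1$ cubes of radius $R$. Suppose that each of them lies in an $(M,E)$-nonresonant cube of radius at most $R/4$, such that all sites within distance $w$ of its boundary are $(\ell,m,E)$-regular. Then $x$ is $(L,m-1/\ell-5JR/L,E)$-regular.
\end{lemma}

\begin{proof}
Let $f=(H_\om-E)\psi$, and let $z\in\La_{L-R}(x)$ be irregular. Apply \eqref{eq:NR} to its cube, and then iterate \eqref{eq:regular} $\lceil w/2\ell\rceil$ times, starting from the boundary layer. This gives
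\begin{equation}\label{eq:pass}
\|\psi\|_{Q_z}\le CR^{3/2}M\big(e^{-mw/2}[\psi]_{z,R}+e^{B\ell}[f]_{z,R}\big)\le\tfrac12[\psi]_{z,R}+e^{B\ell+R}[f]_{z,R}.
\end{equation}
Let $\Theta(0)=0$. Let $\Theta$ have slope $0$ within distance $R$ of the numbers $|z-x|$, for irregular $z\in\La_L(x)$, and slope $m-1/\ell$ elsewhere. Put
\[
\Psi=\max_{|z-x|\le L}e^{-\Theta(|z-x|)}\|\psi\|_{Q_z}\geq\|\psi\|_{Q_x}.
\]
If the maximum is attained in $\La_{L-R}(x)$, then \eqref{eq:regular} or \eqref{eq:pass} gives $\Psi\le\frac12\Psi+e^{B\ell+R}[f]_{x,L}$, so $\Psi\le e^{BL}[f]_{x,L}$. Otherwise $\Psi\le e^{-(m-1/\ell)(L-5JR)}[\psi]_{x,L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:edge} has no rate, while Theorem \ref{thm:res}(b) needs one. We first close this gap.

\step{Step 1: A rate at the edge.}
Choose a large even integer $Y_0$ and then a large $\ell_0\geq Y_0^2$. Set
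\[
Y_n=2^nY_0,\qquad \ell_{n+1}=Y_n^3\ell_n,\qquad m_{n+1}=m_n-23/Y_n .
\]
Then $m_n\geq\frac34m_0$ and $\ell_n\geq Y_n^2$. Let $P_n$ be the probability that some site of $\La_{\ell_n}$ is not $(\ell_n,m_n,0)$-regular. By Theorem \ref{thm:edge}, we may assume $P_0\le e^{-\sqrt{Y_0}}$.

Write $\ell,L,Y$ for $\ell_n,\ell_{n+1},Y_n$, and cover $\La_{4L}$ by $CY^9$ cubes $\La_\ell(x)$ with $x\in\ell\Z^3$. By (F1), outside an event of probability $CY^{18}P_n^2$, all bad sites of $\La_{4L}$ lie in a single cube $\La_{5D\ell}(x)$ with $x\in\ell\Z^3$. Apply Theorem \ref{thm:res}(a), with $r=Y^2\ell$ and $t=Y$, around every grid point of $\La_{3L}$. Then apply Lemma \ref{lem:descent} to each site of $\La_L$, with $J=1$, $w=r/2$, $R=4r$ and $M=e^{Y\ell}$. We obtain
\[
P_{n+1}\le CY_n^{18}P_n^2+CY_n^9e^{-cY_n}.
\]
By induction, $P_n\le e^{-\sqrt{Y_n}}$. Since $\log\ell_n=O(n^2)$, we have $P_n\le\ell_n^{-100}$ for all large $n$.

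\step{Step 2: Induction in an interval.}
Take $L_0=\ell_n$ with $n$ large, and let $I=[0,e^{-(B+1)L_0}]$ and $L_{j+1}=L_j^{16}$. We claim that there are $m_j'\geq\frac23m_0$ with
\begin{equation}\label{eq:fixed}
\PP\big(0\text{ is not $(L_j,m_j',E)$-regular}\big)\le L_j^{-100}\qquad\text{for all }E\in I .
\end{equation}
For $j=0$, this follows from Step 1 and (F1). Assume it for $\ell=L_j$, and let $L=L_{j+1}$ and $m_{j+1}'=m_j'-9/\ell$.

Fix an $e^{-(B+1)\ell}$-net of $I$. Let $\mathcal N_x$ be the event that, at each energy of the net, $\La_{2L}(x)$ does not contain $\ell$ bad sites at mutual distances greater than $2D\ell$. By independence,
\[
\PP(\mathcal N_x^c)\le e^{(B+2)\ell}(CL^3\ell^{-100})^\ell\le e^{-3\ell}.
\]
On $\mathcal N_x$, for every $E\in I$, the sites of $\La_{2L}(x)$ which are not $(\ell,m_j'-3/\ell,E)$-regular are covered by $\ell$ cubes of radius $2D\ell$. Let $w=\ell^{12}$. For each $z\in\La_L(x)$, one of the cubes $\La_{4iw}(z)$ with $1\le i\le\ell+1$ has no such site within distance $w$ of its boundary.

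Call a cube \emph{near $x$} if its center is in $\La_L(x)$ and its radius is at most $\ell^{14}$. There are at most $CL^4$ of them. Lemma \ref{lem:descent}, with $R=\ell^{14}$ and $J=\ell$, shows that on $\mathcal N_x$, for every $E\in I$,
\begin{equation}\label{eq:implication}
\text{all cubes near $x$ are $(e^{3\ell^{11}},E)$-nonresonant}\ \Longrightarrow\ x\text{ is $(L,m_{j+1}',E)$-regular}.
\end{equation}
Theorem \ref{thm:res}(b) now gives \eqref{eq:fixed} for $j+1$.

\step{Step 3: All energies at once.}
Keep $\ell$ and $L$, and let $|x-y|>6L$. Let $H^x$ and $H^y$ be the Hamiltonians obtained by setting the charges equal to $a$ outside $\La_{3L}(x)$ and $\La_{3L}(y)$, respectively. They are independent. Their potentials differ from $V_\om$ by at most $Ce^{-\gamma L}$ on $\La_{2L}(x)$ and $\La_{2L}(y)$, respectively.

Consider the Dirichlet eigenvalues below $2$ of $H^x$ in all cubes near $x$, and let $\Sigma$ be the set of their nearest points in $I$. Then $\#\Sigma\le CL^7$. Condition on $H^x$, and use Theorem \ref{thm:res}(b) and (F2). With probability at least $1-CL^{11}e^{-3\ell}$, all cubes near $y$ are $(3e^{\ell^{11}},E')$-nonresonant for $H^y$ and for all $E'\in\Sigma$.

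Let $E\in I$. On this event, if $\dist(E,\Sigma)\le e^{-2\ell^{11}}$, then (F2) gives the hypothesis of \eqref{eq:implication} at $y$. Otherwise (F3) and (F2) give it at $x$. Therefore, for $j\geq1$ and $|x-y|>6L_j$,
\begin{equation}\label{eq:two}
\PP\big(\text{for each $E\in I$, $x$ or $y$ is $(L_j,m_0/2,E)$-regular}\big)\geq1-e^{-L_{j-1}} .
\end{equation}

\step{Step 4: Conclusion.}
This step is standard \cite{vDK,GK}. The spectral measure of $H_\om$ is carried by the energies $E$ for which $H_\om\psi=E\psi$ has a nonzero polynomially bounded solution \cite[Section C5]{Sim}. Take such a $\psi$ with $E\in I$, and a site $x$ with $\|\psi\|_{Q_x}>0$. Then $x$ is not $(L_j,m_0/2,E)$-regular for large $j$.

By \eqref{eq:two} and the Borel-Cantelli lemma, outside a null set independent of $E$ and $\psi$, all sites $y$ with $6L_j<|y-x|\le30L_{j+1}$ are then regular for large $j$. For $12L_j<|y-x|\le12L_{j+1}$, we can thus iterate \eqref{eq:regular} at least $|y-x|/3L_j$ times. This gives $\|\psi\|_{Q_y}\le C_\psi e^{-m_0|y|/7}$, and (i) follows by elliptic regularity. Statement (iii) follows in the same way from \eqref{eq:fixed}.

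For (ii), let $(\psi_i)$ be an orthonormal eigenbasis of the range of $\one_I(H_\om)$. The heat kernel bound gives $\sum_i\|\psi_i\|_{Q_z}^2\le C$ for all $z$. The supremum in (ii) is at most $\sum_i\|\psi_i\|_{Q_x}\|\psi_i\|_{Q_y}\le C$. On the event in \eqref{eq:two}, this sum is at most $CL_j^3e^{-m_0L_j/2}$, by \eqref{eq:regular} and the Cauchy-Schwarz inequality. It remains to choose $j$ with $6L_j<|x-y|\le6L_{j+1}=6L_{j-1}^{256}$.
\end{proof}

\section{Analysis at the spectral edge}\label{sec:edge}

This section proves Theorem \ref{thm:edge}. Subsection \ref{sub:setup} introduces a Lyapunov exponent at the energy $0$, and Subsection \ref{sub:positive} shows that it is positive. Subsection \ref{sub:regular} turns this into regularity.

\subsection{One charge at a time, and the Lyapunov exponent}\label{sub:setup}

By \eqref{eq:local}, we can fix $\phi(x)=C_*e^{-\gamma|x|/2}$ such that $|V_{\om^s}-V_{\om^{s'}}|\le\phi^2/2$ for all $s,s'\in\cU$. Given $\om\in\Om$, $s_0\in S$ and $\eps\in(0,1]$, define
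\begin{equation}\label{eq:BS}
\begin{gathered}
H^+=H_{\om^{s_0}}+\eps+\phi^2,\qquad A=\phi(H^+)^{-1}\phi,\\
\xi_s=\big(1+\phi^{-2}(V_{\om^{s_0}}-V_{\om^s})\big)^{1/2},\qquad K_s=\xi_sA\xi_s .
\end{gathered}
\end{equation}
Then $0\le A\le1$ and $H_{\om^s}+\eps=H^+-\phi^2\xi_s^2$. The Birman-Schwinger operator $K_s$ is holomorphic in $s\in\cU$. For real $s$ we have $\xi_s\asymp1$ and
\begin{equation}\label{eq:norm}
\|K_s\|=\sup_{\psi\in C_c^\infty}\frac{\|\phi\xi_s\psi\|^2}{\lan\psi,H^+\psi\ran}.
\end{equation}
By \eqref{eq:deep}, and since $\phi\xi_s$ is bounded,
\begin{equation}\label{eq:cross}
\|K_s\|\le1\quad(s\in S),\qquad \|K_{b_*}\|\geq1+c .
\end{equation}

Fix $C_1=4+\sup_\om\|V_\om\|_\infty+3C_*^2$, which bounds all potentials that occur below. Let $\lambda$ be the corresponding constant of Lemma \ref{lem:positive}. A positive function $u$ on $\R^3$ is \emph{admissible} if $|\log u(x)-\log u(y)|\le\lambda|x-y|$. Define
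\[
d_\om(x,y)=\max\big\{\log u(y)-\log u(x):\ u\text{ admissible},\ H_\om u\geq0\big\},
\]
where $H_\om u\geq0$ is meant in the sense of distributions. Such $u$ exist: normalize $(H_\om+\eps)^{-1}\one_0$ at the origin, and let $\eps\to0$ along a subsequence. The maximum is attained by the Arzel\`a-Ascoli theorem. This is a version of the metric problem of \cite{AS}; see also \cite{Szn}.

The function $d_\om$ is stationary and upper semicontinuous in $\om$. It obeys the triangle inequality and $|d_\om(x,y)|\le\lambda|x-y|$. By the subadditive ergodic theorem, for each site $z$, the ratio $d_\om(0,nz)/n$ converges almost surely and in $L^1$ to a constant $\alpha(z)$.

The function $\alpha$ is subadditive, positively homogeneous, and invariant under the symmetries of the cube. In particular, $\alpha(2z_1,0,0)\le\alpha(z)+\alpha(z_1,-z_2,-z_3)=2\alpha(z)$. Hence
\begin{equation}\label{eq:alpha}
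\alpha(\pm e_i)=:\alpha_1\geq0\quad(i=1,2,3),\qquad \alpha(z)\geq\alpha_1|z| .
\end{equation}

\subsection{Positivity of the Lyapunov exponent}\label{sub:positive}

\begin{theorem}\label{thm:positive}
We have $\alpha_1>0$.
\end{theorem}

The idea is as follows. If $\alpha_1=0$, a typical Green function between two points at distance $L$ has size $e^{-o(L)}$. We show that, by adjusting the charges within $S$, one can multiply it by $e^{cL}$. This contradicts $H_\om\geq0$ on $\Om$. Local improvements are used in a similar spirit to prove strict inequalities in percolation \cite{AG,vdBK}.

\begin{proof}
Assume that $\alpha_1=0$. All constants in this proof are independent of $\eps$.

\step{Step 1: Supersolutions grow slowly.}
Let $d^R_\om(0,y)$ be the maximum of $\log u(y)-\log u(0)$ over a larger class: the admissible $u$ such that $(H_{\om'}+1/R)u\geq0$ in $\La_R$, for some $\om'\in\Om$ which agrees with $\om$ in $\La_R$. This is an upper semicontinuous function of the charges in $\La_R$. By compactness and \eqref{eq:local}, it decreases to $d_\om(0,y)$ as $R\to\infty$.

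Now $\E|d_\om(0,\pm ne_i)|=o(n)$, and a bounded upper semicontinuous function is a decreasing limit of continuous ones. Hence, for every $\theta>0$, there are integers $n,R$ and a continuous function $X\geq0$ of the charges in $\La_R$ with $\E X\le\theta n$, such that
\begin{equation}\label{eq:X}
\log u(z\pm ne_i)-\log u(z)\le X(\tau_z\om)
\end{equation}
whenever $u$ is admissible and $(H_\om+1/R)u\geq0$ in $\La_R(z)$.

Choose $R_1>R$ such that $\phi^2\le1/(2R)$ on $\La_R(z)$ for $|z|\geq R_1$. Let $\cT_j$ be the event
\[
\sum_{z\in n\Z^3,\ R_1\le|z|\le j}X(\tau_z\om)\le2\theta n\,\#(n\Z^3\cap\La_j).
\]
It is closed and does not involve $\om_0$. For large $j$, it depends only on the charges in $\La_{2j}$. Split the sum into boundedly many sums of independent terms and apply Hoeffding's inequality. This gives $j_0$ such that
\begin{equation}\label{eq:tail}
\PP(\cT_j^c)\le e^{-cj^3}\quad(j\geq j_0),\qquad \PP(\cT)>0\quad\text{for }\cT=\bigcap_{j\geq j_0}\cT_j .
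\end{equation}

From now on, take $s_0=a$ and $\eps\le1/(2R)$ in \eqref{eq:BS}. Let $\om\in\cT$, let $u$ be admissible with $H^+u\geq0$, and put $h=\log u$. Then \eqref{eq:X} applies for $|z|\geq R_1$. For large $j$, the mean of $|h(z)-h(z')|$ over neighbors in $n\Z^3\cap\La_j$ is therefore at most $C\theta n$, with $C$ absolute. By the discrete $\ell^1$ Poincar\'e inequality, the mean of $|h-\bar h|$ on this grid is at most $C\theta j$, where $\bar h$ is the mean of $h$.

If $|h-\bar h|=tj$ at some grid point, then by admissibility $|h-\bar h|\geq tj/2$ on a fraction $c(t/\lambda)^3$ of the grid. Thus $t^4\le C\lambda^3\theta$. We fix $\theta$ so small that this forces $t\le\gamma/8$. Then
\begin{equation}\label{eq:flat}
u(x)\le Ce^{\gamma|x|/4}u(0)\qquad\text{for all }x\in\R^3 .
\end{equation}

\step{Step 2: Compactness.}
Let $\om\in\cT$, $G^+=(H^+)^{-1}$ and $u_z=G^+\one_z$. By Lemma \ref{lem:positive}, $u_z$ is admissible, so it satisfies \eqref{eq:flat}. Since $A\le1$, we have $u_0(0)\le C\lan\one_0,G^+\one_0\ran\le C$. By symmetry of $G^+$,
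\[
u_z(0)\le C\lan\one_0,u_z\ran=C\lan u_0,\one_z\ran\le Ce^{\gamma|z|/4}.
\]
Hence $u_z(x)\le Ce^{\gamma(|x|+|z|)/4}$. Let $G_0=(-\Delta+C_1)^{-1}$. The resolvent identity gives the pointwise kernel bounds $G_0\le G^+\le G_0+CG_0^2+CG_0^2G^+$. Since $G_0^2(x,y)\le e^{-2|x-y|}$, we conclude that
\begin{equation}\label{eq:kernel}
\phi(x)G_0(x,y)\phi(y)\le A(x,y)\le C(1+|x-y|^{-1})e^{-\gamma(|x|+|y|)/4}.
\end{equation}
The right side is square integrable. By interior elliptic estimates, the kernels $G^+$ are locally equicontinuous off the diagonal. The functions $f_z=\phi u_z/u_z(0)$ are locally equicontinuous, and $\phi e^{-\lambda|x|}\le f_z\le Ce^{-\gamma|x|/4}$.

Consider any sequence of data $(\om,\eps,y,y')$, with $\om\in\cT$ and with $y,y'$ sites. Along a subsequence $\om$ converges, and by \eqref{eq:local} so does $\xi_s(x)$, boundedly and uniformly in $s$. By dominated convergence, along a further subsequence:
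\begin{itemize}
\item $f_y$ and $f_{y'}$ converge in $L^2$ to positive functions;
\item $K_s$ converges in Hilbert-Schmidt norm, uniformly on $\cU$, to a holomorphic family $K_s^\infty$.
\end{itemize}
For real $s$, the operator $K^\infty_s\ge0$ has a strictly positive kernel, by \eqref{eq:kernel}. By the Perron-Frobenius theorem, $\|K_s^\infty\|$ is a simple eigenvalue with a positive eigenfunction. Hence $\|K_s^\infty\|$ is real analytic on $[a,b_*]$. It also satisfies \eqref{eq:cross}.

\step{Step 3: A local pattern which keeps the pole away.}
For $\om\in\cT$, let $\mu(s,\om)$ be the increasing limit of $\|K_s\|$ as $\eps\downarrow0$. It does not involve $\om_0$, and by \eqref{eq:norm} it is lower semicontinuous in $\om$. By Step 2 it is analytic in $s$, at most $1$ on $S$, and larger than $1$ at $b_*$. Hence $\mu(s,\om)<1$ for all but finitely many $s\in S$.

Let $\cT'\subset\cT$ be the support of the restriction of $\PP$ to $\cT$. We regard it as a compact subset of $S^{\Z^3\setminus\{0\}}$. It is covered by the closed sets $\{\mu(s,\cdot)\le1-1/p\}$, where $p\in\mathbb N$ and $s$ runs through a countably infinite subset of $S$. By Baire's theorem, one of these sets contains a nonempty set $O\cap\cT'$, where $O$ is open and depends on finitely many charges.

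Since $\|\xi_s^2-\xi_{s'}^2\|_\infty\le C|s-s'|$, there is a closed interval $\cJ\subset[a,b]$ with $\nu(\cJ)>0$ such that
\begin{equation}\label{eq:sub}
\|K_s\|\le1-c\qquad\text{for all }s\in\cJ,\ \om\in O\cap\cT'\text{ and all }\eps .
\end{equation}
The event $\cA=O\cap\cT'\cap\{\om_0\in\cJ\}$ has positive probability. Call a site $k$ \emph{active} if $\tau_k\om\in\cA$.

\step{Step 4: The Green function depends on the active charges.}
For sites $y,y'$, let $G=(H_\om+\eps)^{-1}$ and
\[
u=G\one_y,\qquad v=G\one_{y'},\qquad g=\lan\one_y,G\one_{y'}\ran,\qquad w_k=\frac1g\int e^{-\gamma|x-k|}uv\,dx .
\]
Let $S_\eta$ be the set of $s\in S$ such that both $[s-t,s-t/2]$ and $[s+t/2,s+t]$ meet $S$ for all $0<t\le\eta$. By Lebesgue's density theorem, $\nu(S_\eta)\to1$ as $\eta\to0$. Call $k$ \emph{useful} if $\om_k\in S_\eta$ and $|\partial_{\om_k}\log g|\geq\eta w_k$. We claim that there are $\eta,c>0$, independent of $y,y',k,\eps$, such that
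\begin{equation}\label{eq:useful}
\E[w_k;\ k\text{ useful}]\geq c\,\E[w_k;\ k\text{ active}].
\end{equation}

By translation, we may take $k=0$. Fix the other charges in $O\cap\cT'$, and let $s=\om_0$ vary in $\cJ$. The numbers $g^+=\lan\one_y,G^+\one_{y'}\ran$ and $Z=u_y(0)u_{y'}(0)$ do not depend on $s$. The resolvent identity gives
\[
g=g^++Z\,T(s),\qquad T(s)=\int\xi_sf_y\,(1-K_s)^{-1}\xi_sf_{y'}\,dx,
\]
as well as $\phi\xi_su=u_y(0)(1-K_s)^{-1}\xi_sf_y$ and the same formula for $v$. The functions $f_y,f_{y'}$ are bounded in $L^2$ and bounded below on $Q_0$. By \eqref{eq:sub} and the positivity of the kernel of $K_s$, we get, uniformly for $s\in\cJ$,
\begin{equation}\label{eq:distortion}
T(s)\asymp1,\qquad w_0\asymp\frac Z{g^++Z},\qquad |\partial_s\log g|\asymp|T'(s)|\,w_0 .
\end{equation}
Thus $w_0$ varies by a bounded factor on $\cJ$. To prove \eqref{eq:useful}, it suffices to show that $\nu\{s\in\cJ:|T'(s)|\le\eta\}\to0$ as $\eta\to0$, uniformly in the data.

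If this fails, take a sequence of data which witnesses the failure and apply Step 2. By \eqref{eq:sub}, $T$ converges in a complex neighborhood of $\cJ$ to a function $T_\infty$, given by the same formula with the limiting objects. Its derivative vanishes on a set of positive measure, so $T_\infty$ is constant on $\cJ$.

By \eqref{eq:cross}, there is a first point $s_*$ to the right of $\cJ$ with $\|K^\infty_{s_*}\|=1$. The function $T_\infty$ is analytic, hence constant, on $[\min\cJ,s_*)$. But as $s\uparrow s_*$,
\[
(1-K_s^\infty)^{-1}=(1-\|K_s^\infty\|)^{-1}\,\Pi_s+O(1),
\]
where $\Pi_s$ converges to the projection onto a positive function. Hence $T_\infty(s)\to+\infty$. This contradiction proves \eqref{eq:useful}.

\step{Step 5: Active sites cannot be avoided.}
Take $y=0$ and $y'=Le_1$. We show that
\begin{equation}\label{eq:many}
\sum_{k\text{ active}}w_k\geq cL\qquad\text{with probability tending to $1$ as }L\to\infty,
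\end{equation}
on an event which does not depend on $\eps$.

Choose a large integer $N_1$ and then a large integer $r$. Tile $\R^3$ by translates of $\La_{N_1r}$, called blocks. The event
\[
\cA^r=O\cap\{\om_0\in\cJ\}\cap\bigcap_{j_0\le j\le r}\cT_j
\]
contains $\cA$ and depends only on the charges in $\La_{2r}$. In each block, fix $N_1$ disjoint cubes $\La_{2r}(k)$. The block is \emph{empty} if $\tau_k\om\notin\cA^r$ for all these $k$. It is \emph{spoiled} if $\tau_k\om\notin\cT_j$ for some site $k$ of the block and some $j>r$. Almost surely, a block which is neither empty nor spoiled contains an active site.

Fix $N$ distinct blocks. They are empty independently, each with probability at most $(1-\PP(\cA))^{N_1}$. For large $N_1$, the probability that at least $N/4$ of them are empty is at most $100^{-N}$.

Suppose that at least $N/4$ of them are spoiled, and choose a witness $(k,j)$ in each. By Vitali's lemma, there is a subfamily of witnesses whose cubes $\La_{2j}(k)$ are disjoint, and whose tripled cubes meet all these spoiled blocks. Each tripled cube meets at most $C(j/r)^3$ blocks, so $\sum j^3\geq cr^3N$ over the subfamily. By independence, \eqref{eq:tail}, and a union bound over subfamilies, this has probability at most
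\[
e^{-c'r^3N}\Big(1+\sum_{j>r}e^{-cj^3/2}\Big)^{N(2N_1r+1)^3}\le100^{-N}
\]
for large $r$.

There are at most $26^N$ self-avoiding chains of $N$ touching blocks which start at the origin. Every curve from $Q_y$ to $Q_{y'}$ meets the closures of all blocks of such a chain, with $N=\lfloor cL\rfloor$. Let $U$ be the union of the triples of the blocks which contain an active site. With probability tending to $1$, every such curve therefore has length at least $c_0L$ inside $U$, for some $c_0>0$.

On this event, let $\Theta(x)$ be the infimum of the length inside $U$ over all curves from $Q_y$ to $x$, truncated at $c_0L$. Then $\Theta=0$ on $Q_y$, $\Theta=c_0L$ on $Q_{y'}$, and $|\nabla\Theta|\le\one_U$ almost everywhere. Since $\operatorname{div}(u\nabla v-v\nabla u)=v\one_y-u\one_{y'}$, and since $u$ and $v$ are admissible,
\[
c_0Lg=\int\nabla\Theta\cdot(u\nabla v-v\nabla u)\le C\int_Uuv\le Cg\sum_{k\text{ active}}w_k .
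\]
This is \eqref{eq:many}.

\step{Step 6: Conclusion.}
Let $\om'\in\Om$. By the Feynman-Kac formula, $\log g$ is a convex function of the potential along the segment from $V_\om$ to $V_{\om'}$. Also $g(\om')\le1/\eps$, because $H_{\om'}\geq0$. Hence
\begin{equation}\label{eq:jensen}
\log\frac1\eps\geq\log g(\om')\geq\log g(\om)-\frac1g\int(V_{\om'}-V_\om)\,uv .
\end{equation}
Take a finite set of useful sites and $0<t\le\eta$. At each of these sites, move $\om_k$ within $S$ by an amount between $t/2$ and $t$, in the direction of the sign of $\partial_{\om_k}\log g$. Let $\om'$ be the result.

By \eqref{eq:local} and Cauchy's estimate on the complex line through $\om$ and $\om'$, the difference between $V_{\om'}-V_\om$ and its linearization is at most $Ct^2\sum_ke^{-\gamma|x-k|}$, where the sum runs over the chosen sites. So the right side of \eqref{eq:jensen} is at least $\log g(\om)+(\eta t/2-Ct^2)\sum_kw_k$. Fix $t$ small, and exhaust the useful sites. By \eqref{eq:useful} and \eqref{eq:many}, there is $c_1>0$, independent of $\eps$, such that
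\begin{equation}\label{eq:gain}
\E\log g\le\log(1/\eps)-c_1L\qquad\text{for large }L .
\end{equation}

Now use \eqref{eq:X} once more, this time with $\theta=c_1/2$. This gives new $n',R',X'$. Fix $\eps\le\min(1/R',1/(2R))$, and let $L$ be a multiple of $n'$. We apply \eqref{eq:X} to $v$ along the first coordinate axis. Since $v(y')\geq c$ by Lemma \ref{lem:positive}, and $g\geq cv(0)$, we get
\[
\E\log g\geq-C-c_1L/2 .
\]
This contradicts \eqref{eq:gain} as $L\to\infty$.
\end{proof}

\subsection{Regular sites: proof of Theorem \ref{thm:edge}}\label{sub:regular}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Approximate the sites of $\La_{2\ell}$ by a grid of mesh $\lfloor\ell/N\rfloor$, with $N$ large and fixed. The number of grid points is bounded. By stationarity, \eqref{eq:alpha} and Theorem \ref{thm:positive}, with probability tending to $1$,
\[
d_\om(z,y)\geq\tfrac34\alpha_1\ell\qquad\text{for all sites }z\in\La_\ell\text{ and all sites $y$ with }|y-z|=\ell-2 .
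\]
Fix such a $z$. For each such $y$, take the function which attains $d_\om(z,y)$, normalized to equal $1$ at $y$. Let $U$ be the sum of these functions. Then $H_\om U\geq0$, and
\[
U\geq c\ \text{ on }\partial\La_{\ell-2}(z),\qquad U\le C\ell^2e^{-3\alpha_1\ell/4}\ \text{ on }Q_z .
\]
By \eqref{eq:gs} and \eqref{eq:poincare1}, the latter used on $\La_{\ell+1}(z)$, the Dirichlet restriction of $H_\om$ to $\La_\ell(z)$ has an inverse $G$ with $\|G\|\le e^{C\ell}$.

Let $\psi\in H^2(\La_\ell(z))$, and put $\psi_0=\psi-GH_\om\psi$. Then $H_\om\psi_0=0$ in $\La_\ell(z)$, so $|\psi_0|\le C[\psi_0]_{z,\ell}$ on $\partial\La_{\ell-2}(z)$. The maximum principle holds because the Dirichlet restriction is strictly positive. It gives $|\psi_0|\le C[\psi_0]_{z,\ell}\,U$ in $\La_{\ell-2}(z)$. This proves \eqref{eq:regular} for large $\ell$, with $m_0=\min(1,\alpha_1/2)$ and a suitable $B$.
\end{proof}

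\section{Resonance estimates}\label{sec:res}

Both parts of Theorem \ref{thm:res} follow from Cartan's estimate for a determinant. In part (a) we vary one charge, and it is essential that the logarithm of the determinant has size $O(\ell)$ rather than $O(\ell^3)$.

\begin{proof}[Proof of Theorem \ref{thm:res}(a)]
Fix all charges except $\om_0$. We may assume that the sites of $\La_r\setminus\La_{5D\ell}$ are regular for some value $\om_0=s_0\in S$. Define $H^+,A,K_s$ by \eqref{eq:BS}, now with $\eps=0$ and with Dirichlet conditions on $\La=\La_r$.

The bounds \eqref{eq:cross} remain valid. Indeed, \eqref{eq:local} shows that $H_{\om^{b_*}}\geq-1$ on functions which vanish for $|x|\le\ell/2$. By \eqref{eq:deep} and the IMS formula, its Dirichlet restriction to $\La_\ell$ then has an eigenvalue below $-2$.

\step{Step 1: A lower bound for $H^+$.}
Let $\psi$ be the normalized ground state of $H^+$, extended by zero, and suppose that its eigenvalue $E_+$ is at most $1$. Let $u$ be admissible with $H_{\om^{s_0}}u\geq0$. Then $\cE_u(\psi;\La)+\|\phi\psi\|^2\le E_+$, in the notation of \eqref{eq:gs}.

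Let $z$ maximize $\|\psi\|_{Q_z}$. If $z\in\La_{5D\ell}$ or $\La_\ell(z)\not\subset\La$, then \eqref{eq:poincare1} gives $\|\psi\|_{Q_z}\le e^{C\ell}\sqrt{E_+}$. Otherwise $z$ is regular, and the same bound follows from \eqref{eq:regular} and $\|(E_+-\phi^2)\psi\|\le C\sqrt{E_+}$. Since $\|\psi\|_{Q_z}\geq c\ell^{-3}$, we obtain $H^+\geq e^{-C\ell}$. So there is $\ell_1=C\ell$ such that
\begin{equation}\label{eq:far}
\|\phi\psi\|^2_{\La\setminus\La_{\ell_1}}\le e^{-\ell}\lan\psi,H^+\psi\ran\qquad\text{for all }\psi\in H_0^1(\La).
\end{equation}
We require $r\geq\ell_1+2$.

\step{Step 2: Counting eigenvalues.}
By \eqref{eq:cross}, there is $s_1\in[a,b_*]$ with $\|K_{s_1}\|=1+e^{-C_2\ell}$, where $C_2$ is chosen below. Let $\mu_1\geq\mu_2\geq\cdots$ be the eigenvalues of $K_{s_1}$. The operator $H^+-\mu_1^{-1}\phi^2\xi_{s_1}^2$ has a positive ground state $u$ with eigenvalue $0$. Its quadratic form $q$ therefore satisfies $q(\psi)\geq\cE_u(\psi;\La)$, and $\log u$ is $\lambda$-Lipschitz on $\La_{\ell_1}$.

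For $\sigma\geq1$, subdivide $\La_{\ell_1}$ dyadically into the maximal cubes $\Gamma$ whose side is at most $c(\sigma+\dist(0,\Gamma))$, with $c$ small. Only boundedly many cubes are subdivided in each generation. So the number of cubes is
\[
N(\sigma)\le1+C\log_+(C\ell/\sigma).
\]
Let $\mathcal H_\sigma\subset H_0^1(\La)$ be the subspace on which $\int_\Gamma\psi/u=0$ for all $\Gamma$. For $\psi\in\mathcal H_\sigma$, \eqref{eq:poincare2} gives
\begin{equation}\label{eq:cubes}
\|\phi\psi\|_\Gamma^2\le Ce^{\sigma-\gamma\dist(0,\Gamma)/2}\,\cE_u(\psi;\Gamma).
\end{equation}
Summing over $\Gamma$ and using \eqref{eq:far}, we get $\lan\psi,H^+\psi\ran\le Ce^\sigma q(\psi)$ on $\mathcal H_\sigma$. By the min-max principle,
\begin{equation}\label{eq:count}
\#\{i:1-\mu_i/\mu_1<ce^{-\sigma}\}\le N(\sigma).
\end{equation}
The constants do not depend on $C_2$. In particular $1-\mu_2/\mu_1\geq e^{-C\ell}$. We can thus fix $C_2$ so that $1-\mu_i\geq\frac12(1-\mu_i/\mu_1)$ for all $i\geq2$.

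\step{Step 3: The Hilbert-Schmidt norm.}
Let $X=\{|x|\le\ell^{1/3}\}$. By \eqref{eq:far} and \eqref{eq:cubes},
\[
\|\phi\psi\|^2_{\La\setminus X}\le e^{-c\ell^{1/3}}\lan\psi,H^+\psi\ran\qquad\text{on }\mathcal H_1 .
\]
Hence $A=\one_XA+A_1+A_2$, where $A_1$ has rank at most $C\log\ell$ and norm at most $1$, and $\|A_2\|\le e^{-c\ell^{1/3}}$. We insert this in the right side of \eqref{eq:factor} and obtain
\[
\|A\|_2\le C\big(1+|X|^{1/2}+\sqrt{\log\ell}+|\La|^{1/2}e^{-c\ell^{1/3}}\big)\le C\sqrt\ell .
\]

\step{Step 4: Conclusion.}
Let $F(s)=\det_2(1-K_s)$. By Step 3 and \eqref{eq:det}, $|F|\le e^{C\ell}$ on $\cU$. At $s_1$, the eigenvalues $\mu_i\le1/2$ contribute a factor at least $e^{-C\ell}$ to $|F|$, and so does $\mu_1$. There are at most $C\ell$ other eigenvalues, and \eqref{eq:count} gives
\[
\sum_{i\geq2,\ \mu_i>1/2}\log\frac1{1-\mu_i}\le C\ell+\int_1^\infty(N(\sigma)-1)\,d\sigma\le C\ell .
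\]
Thus $|F(s_1)|\geq e^{-C\ell}$. By Lemma \ref{lem:cartan}, $\nu\{s:|F(s)|\le e^{-t\ell}\}\le Ce^{-ct}$.

For $s\in S$, all eigenvalues $\mu$ of $K_s$ lie in $[0,1]$, where $(1-\mu)e^\mu\le1$. Hence $0\le F(s)\le e(1-\|K_s\|)$, and on $\La$ we have
\[
H_{\om^s}\geq(1-\|K_s\|)H^+\geq e^{-C\ell}F(s).
\]
The claim follows from (F3), after shifting $t$ by a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}(b)]
We adapt the resampling argument of \cite{Bou,Kru}. Let $\La$ be the given cube, so that $|\La|\le C\ell^{42}$.

\step{Step 1: Removing the bad sites.}
Partition $\Z^3$ into boxes of side $2D\ell+1$. Call a site $z$ \emph{suspect} if, for some union $\cD$ of boxes, the conditional probability that $z$ is bad, given the charges outside $\cD$, exceeds $\ell^{-50}$. This event depends only on the charges in $\La_{D\ell}(z)$, which meets at most $8$ boxes. By Markov's inequality, it has probability at most $2^8\ell^{-50}$.

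Outside an event of probability $(C\ell^{-8})^\ell$, the suspect sites of $\La$ are covered by $\ell$ cubes of radius $2D\ell$. There is then a nonempty union $\cD$ of at most $C\ell$ boxes, all within distance $D\ell$ of $\La$, which contains the sites of $\La_{D\ell}(z)$ for every suspect $z\in\La$.

Given the charges outside $\cD$, each site of $\La$ is bad with probability at most $\ell^{-50}$. So there is $\bar\om\in\Om$, equal to $\om$ outside $\cD$, with no bad site in $\La$. There are at most $e^{\ell^2}$ possible sets $\cD$. It therefore suffices to fix $\cD$ and $\bar\om$, and to show that nonresonance fails with probability at most $e^{-\ell^3}$ with respect to the $n\le C\ell^4$ charges in $\cD$.

\step{Step 2: A reference operator.}
In the rest of this proof, let $\phi=e^{-\gamma\dist(\cdot,\cD)/2}$ and
\[
T_\om=H_\om-E-i\one_{\La^c},\qquad T^+=T_{\bar\om}-i\phi^2,\qquad A=\phi(T^+)^{-1}\phi .
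\]
Suppose that $\|\psi\|=1$ and $\|T^+\psi\|=\delta\le1$. Taking imaginary parts gives $\|\psi\|_{\La^c}^2+\|\phi\psi\|^2\le\delta$, so $\|(H_{\bar\om}-E)\psi\|\le3\sqrt\delta$. A site which maximizes $\|\psi\|_{Q_z}$ is either regular or outside $\La$. Hence $\|\psi\|_{Q_z}\le6e^{B\ell}\sqrt\delta$ for all $z$, and summing over $\La$ gives $\delta\geq e^{-C\ell}$.

The same argument applies to $T_{\bar\om}$ and to both adjoints. Thus $T^+$ and $T_{\bar\om}$ have inverses of norm at most $e^{C\ell}$. Taking imaginary parts also gives $\|A\|\le1$.

Let $X$ be the $C\ell$-neighborhood of $\cD$, with $C$ large, so that $|X|\le C\ell^4$. By \eqref{eq:factor}, $\|\one_XA\|_2\le C|X|^{1/2}$. By the resolvent identity, $\|\one_{X^c}A\|_2\le e^{C\ell}\|\phi\|_{X^c}\le1$. Hence $\|A\|_2^2\le C\ell^4$.

\step{Step 3: Conclusion.}
Let the charges in $\cD$ range over $\cU$. By \eqref{eq:local}, the function $\xi_\om=i+\phi^{-2}(V_\om-V_{\bar\om})$ is bounded and holomorphic in them. We have $T_\om=T^++\phi\xi_\om\phi$. Put $F(\om)=\det_2(1+\xi_\om A)$. By \eqref{eq:det}, $|F|\le e^{C\ell^4}$.

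At $\bar\om$, we have $(1+iA)^{-1}=1-i\phi T_{\bar\om}^{-1}\phi$. So all eigenvalues $\mu$ of $iA$ satisfy $|1+\mu|\geq e^{-C\ell}$. At most $C\ell^4$ of them have $|\mu|>1/2$. Therefore $|F(\bar\om)|\geq e^{-C\ell^5}$.

By Lemma \ref{lem:cartan} with $t=\ell^5$, we have $|F(\om)|\geq e^{-C\ell^{10}}$ outside an event of probability $C^ne^{-c\ell^5}\le e^{-\ell^3}$. For such $\om$, \eqref{eq:det} and the identity
\[
T_\om^{-1}=(T^+)^{-1}-(T^+)^{-1}\phi\,(1+\xi_\om A)^{-1}\xi_\om\phi\,(T^+)^{-1}
\]
give $\|T_\om^{-1}\|\le e^{C\ell^{10}}$. The claim follows from (F3).
\end{proof}

\appendix
\section{Positive solutions and determinants}\label{app}

Throughout, $C_1\geq4$, $|W|\le C_1$ and $G_0=(-\Delta+C_1)^{-1}$.

\begin{lemma}\label{lem:positive}
There are $\lambda,c>0$, depending only on $C_1$, such that the following hold for real $W$. If $u>0$ solves $(-\Delta+W)u=0$ in a cube, then $\log u$ is $\lambda$-Lipschitz at distance at least $1$ from the boundary. If $-\Delta+W\geq\eps>0$ on $\R^3$, then $u=(-\Delta+W)^{-1}\one_z$ satisfies $u\geq c$ on $Q_z$, and $\log u$ is $\lambda$-Lipschitz on $\R^3$.
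\end{lemma}

\begin{proof}
The first claim follows from Harnack's inequality and the interior gradient estimate \cite{GT}. For the second, the Feynman-Kac formula gives $u\geq G_0\one_z$, so $u>0$ and $u\geq c$ on $Q_z$. Thus $u$ solves the homogeneous equation with the bounded potential $W-\one_z/u$, and the first claim applies after increasing $\lambda$.
\end{proof}

Let $u>0$ be locally Lipschitz with $(-\Delta+W)u\geq0$ in an open set $\La$. Testing against $|\psi|^2/u$ gives, for $\psi\in C_c^\infty(\La)$ and then for $\psi\in H_0^1(\La)$,
\begin{equation}\label{eq:gs}
\lan\psi,(-\Delta+W)\psi\ran\geq\cE_u(\psi;\La):=\int_\La u^2|\nabla(\psi/u)|^2 .
\end{equation}
Suppose that $\log u$ is $\lambda$-Lipschitz on a cube $\Gamma$ of side $r$. For $\psi\in H^1(\Gamma)$, Poincar\'e's inequality applied to $\psi/u$ gives
\begin{align}
\|\psi\|_\Gamma^2&\le e^{Cr}\big(\cE_u(\psi;\Gamma)+\|\psi\|_Q^2\big)&&\text{for every unit cube }Q\subset\Gamma,\label{eq:poincare1}\\
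\|\psi\|_\Gamma^2&\le e^{Cr}\,\cE_u(\psi;\Gamma)&&\text{if }\textstyle\int_\Gamma\psi/u=0 .\label{eq:poincare2}
\end{align}

Next let $W$ be complex, and let $-\Delta+W$ be invertible, either on $\R^3$ or on a cube with Dirichlet conditions. Let $G_0$ have the same boundary conditions. Let $\phi>0$ be bounded, with $\log\phi$ $1$-Lipschitz, and put $A=\phi(-\Delta+W)^{-1}\phi$. The resolvent identity reads
\begin{equation}\label{eq:factor}
A=\phi G_0\phi+\widetilde G\,(C_1-W)A,\qquad \widetilde G=\phi G_0\phi^{-1}.
\end{equation}
The kernel of $\widetilde G$ is at most $|x-y|^{-1}e^{-|x-y|}$. So $\widetilde G$ is bounded, and $\|\one_X\widetilde G\|_2+\|\widetilde G\one_X\|_2\le C|X|^{1/2}$ for every measurable set $X$.

For a Hilbert-Schmidt operator $K$ with eigenvalues $\mu_i$, the regularized determinant $\det_2(1-K)=\prod_i(1-\mu_i)e^{\mu_i}$ is holomorphic in $K$. We have $\sum_i|\mu_i|^2\le\|K\|_2^2$, and $|(1-\mu)e^\mu|\geq e^{-|\mu|^2}$ for $|\mu|\le1/2$. Carleman's inequalities \cite[Section XI.6]{DS} state that
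\begin{equation}\label{eq:det}
|{\det}_2(1-K)|\le e^{\|K\|_2^2/2},\qquad |{\det}_2(1-K)|\,\|(1-K)^{-1}\|\le e^{(1+\|K\|_2^2)/2}.
\end{equation}

\begin{lemma}\label{lem:cartan}
Let $F$ be holomorphic on $\cU^n$ with $|F|\le e^M$, where $M\ge1$. Suppose that $|F(\bar\om)|\geq e^{-M}$ for some $\bar\om\in[a,b_*]^n$. Then, with $c,C$ independent of $n$, $M$ and $F$,
\[
\nu^{\otimes n}\{|F|\le e^{-tM}\}\le C^ne^{-ct}\qquad\text{for all }t>0 .
\]
\end{lemma}

\begin{proof}
For each boundary point $\om'$ of $[a,b_*]^n$, the function $f(z)=F(\bar\om+z(\om'-\bar\om))$ is holomorphic in a fixed convex neighborhood of $[0,1]$. It satisfies $|f|\le e^M$ and $|f(0)|\geq e^{-M}$. Cartan's estimate in one variable \cite[Lecture 11]{Levin}, used after a conformal map to the disc, shows that $\{z\in[0,1]:|f(z)|\le e^{-tM}\}$ has length at most $Ce^{-ct}$. Integrating in polar coordinates around $\bar\om$, we find that $\{|F|\le e^{-tM}\}\cap[a,b_*]^n$ has Lebesgue measure at most $Cn(b_*-a)^ne^{-ct}$. The claim follows because $\nu$ has a bounded density.
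\end{proof}

\end{document}
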